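\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\fka}{\mathfrak{a}}
\newcommand{\fkg}{\mathfrak{g}}
\newcommand{\fkl}{\mathfrak{l}}
\newcommand{\fkm}{\mathfrak{m}}
\newcommand{\fkn}{\mathfrak{n}}
\newcommand{\fkp}{\mathfrak{p}}
\newcommand{\fkq}{\mathfrak{q}}
\newcommand{\fkt}{\mathfrak{t}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
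\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
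\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\begin{document}

\title[On extensions of locally analytic Steinberg representations]{On the extensions of locally analytic generalized Steinberg representations of $p$-adic reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be a connected reductive group over a finite extension $K$ of $\BQ_p$. We determine the Ext-groups between the locally analytic generalized Steinberg representations of $\bG(K)$ in all degrees. They are the cohomology groups of explicit finite-dimensional complexes made from invariants of the Weyl group. This follows from a formality theorem, which also describes the Yoneda products. We identify the first non-vanishing groups with homogeneous components of a polynomial ring. For split groups of type $A$, $B$ and $C$, we obtain closed formulas for the entire cohomology of the Steinberg representation.
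\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

The study of extensions between generalized Steinberg representations of a $p$-adic reductive group $G$ goes back to Casselman, who computed the cohomology of $G$ with coefficients in them (cf. \cite[Chapter X]{BW}). These representations are indexed by the subsets of the set $\Delta$ of simple roots. For smooth representations, the problem was settled by Dat \cite{Da} and Orlik \cite{Or}. If $G$ is semisimple and the coefficients have characteristic zero, the Ext-group attached to $I,J\subset\Delta$ is a line in degree
$$\delta(I,J):=|I\setminus J|+|J\setminus I|$$
and vanishes in all other degrees. Locally analytic representations admit more extensions, and Breuil \cite{Br} discovered that these carry Hodge-theoretic information. For $\PGL_2(\BQ_p)$, the extensions of the trivial representation by the locally analytic Steinberg representation form a plane, and the $\CL$-invariant of a semistable Galois representation singles out a line in it.

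One is thus led to ask for the locally analytic counterpart of the theorem of Dat and Orlik. Schraen \cite{Sr} treated low degrees for $\GL_3(\BQ_p)$ and found the third $\CL$-invariant in an $\Ext^2$-group. The relevant $\Ext^1$-groups were determined by Ding \cite{Di} for $\GL_n$ and by Gehrmann \cite{Ge} for split groups. The strongest results to date are those of Qian \cite{Q}, which build on his work with Breuil \cite{BQ}. For $\GL_n$, he describes the first non-vanishing Ext-groups and their cup products, and uses them to define higher $\CL$-invariants, called Breuil--Schraen $\CL$-invariants. He \cite{He} has applied them to more general semistable representations. To our knowledge, the Ext-groups have not been determined in all degrees even for $\GL_n$, and for general groups the first non-vanishing ones are known only when they lie in degree at most one.

We solve the problem here for every connected reductive group $\bG$ over a finite extension $K$ of $\BQ_p$. Let $G=\bG(K)$, let $E/K$ be a sufficiently large finite extension, and let $\lambda$ be a dominant weight of $\bG_E$. Let $\Delta$ be the set of simple relative roots. For $I\subset\Delta$, we denote by $P_I$ and $L_I$ the standard parabolic and Levi subgroups and by $V_I$ the locally $K$-analytic generalized Steinberg representation of weight $\lambda$ (cf. Definition \ref{steinberg}). As in \cite{Sr,BQ,Q}, Ext-groups are formed in the category of abstract modules over the distribution algebra $D(G)$.

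Let $\CH_I$ be the locally analytic cohomology ring of $L_I$. It is the exterior algebra on the valuations of the rational characters of $L_I$ and on the basic invariants of the absolute Weyl group of $L_I$ (cf. (\ref{Hexplicit})). For $\Sigma\subset\Delta$, let $\CK_\Sigma$ be the total complex of
\begin{equation}\label{Kintro}
\CH_\Delta\longrightarrow\bigoplus_{\substack{S\subset\Sigma\\|S|=1}}\CH_{\Delta\setminus S}\longrightarrow\bigoplus_{\substack{S\subset\Sigma\\|S|=2}}\CH_{\Delta\setminus S}\longrightarrow\ldots\longrightarrow\CH_{\Delta\setminus\Sigma}.
\end{equation}
The maps are alternating sums of restriction maps, and $\CH^k_{\Delta\setminus S}$ has degree $k+|S|$. For disjoint $\Sigma$ and $\Sigma'$, there is a product $\CK_\Sigma\otimes\CK_{\Sigma'}\to\CK_{\Sigma\sqcup\Sigma'}$ (cf. Section \ref{s:setup}).

\begin{theorem}[Theorem \ref{main}]\label{mainintro}
For all $I,J\subset\Delta$ and all $n\in\BZ$, we have
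$$\Ext^n_G(V_I,V_J)\cong H^{n+|I|-|J|}(\CK_{I\setminus J}).$$
For $J'\subset J\subset I$, the Yoneda product is induced, up to sign, by $\CK_{I\setminus J}\otimes\CK_{J\setminus J'}\to\CK_{I\setminus J'}$.
\end{theorem}

More precisely, the triangulated category generated by the duals of the $V_I$ embeds into the derived category of a finite-dimensional graded algebra with zero differential (cf. Theorem \ref{formality}). This determines all other products as well. Weil restrictions are allowed, so locally $\BQ_p$-analytic representations of $G$ are covered too.

We evaluate the cohomology of (\ref{Kintro}) in closed form in two situations. The first is the lowest degree. Let $\tilde\Delta$ be the Dynkin diagram of $\bG_E$ and $r\colon\tilde\Delta\to\Delta\cup\{0\}$ the restriction of roots. We call $C\subset\tilde\Delta$ \textit{thin} if it is non-empty, connected, and mapped injectively into $\Delta$ by $r$. Consider the $\BN^\Delta$-graded polynomial ring
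\begin{equation}\label{Rring}
\CR:=E[\,v_\alpha,\ \ell_C\mid\alpha\in\Delta,\ C\text{ thin}\,],\qquad \deg v_\alpha=\alpha,\quad\deg\ell_C=\sum_{a\in C}r(a),
\end{equation}
and let $\CR_\Sigma$ be its component of degree $\sum_{\alpha\in\Sigma}\alpha$.

\begin{theorem}[Theorem \ref{bottom}]\label{bottomintro}
We have $\Ext^n_G(V_I,V_J)=0$ for $n<\delta(I,J)$, and
$$\Ext_G^{\delta(I,J)}(V_I,V_J)\cong\CR_{I\setminus J}.$$
For $J'\subset J\subset I$, the Yoneda product of these groups is the multiplication of $\CR$ up to sign.
\end{theorem}

For $\GL_n$, these are the groups studied by Qian, and we recover his results that the cup product is injective and commutative up to sign. For a general split group, the theorem shows that there is one Breuil--Schraen $\CL$-invariant for each connected subdiagram of the Dynkin diagram. Outside type $A$, these are fewer than the parameters of the Hodge filtration (cf. Corollary \ref{Linv} and Remark \ref{count}).

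The second situation concerns the Steinberg representation $V_\emptyset$ in all degrees. Put
$$h_\bG(t):=\sum_{n\ge0}\dim\Ext^n_G(V_\Delta,V_\emptyset)\,t^n.$$
For $\lambda=0$, this is the Poincar\'e polynomial of the cohomology of $G$ with coefficients in $V_\emptyset$. For split semisimple $\bG$, it depends only on the root system.

\begin{theorem}[Theorem \ref{series}]\label{seriesintro}
Let
$$c(t,u):=(2t+t^2)\,u+(1+t)^2\sum_{m\ge2}t^mu^m\prod_{i=2}^{m-1}(1+t^{2i-1}).$$
Then $h_{B_d}=h_{C_d}$, and
\begin{align}
\sum_{d\ge0}h_{A_d}(t)\,u^d&=\frac{1+\sum_{d\ge1}t^{d+1}u^d\prod_{i=2}^{d}(1+t^{2i-1})}{1-c(t,u)},\label{typeA}\\
\sum_{d\ge0}h_{C_d}(t)\,u^d&=\frac{1+\sum_{d\ge1}t^{3d-1}u^d\prod_{i=1}^{d-1}(1+t^{4i-1})}{1-c(t,u)}.\label{typeC}
\end{align}
\end{theorem}

Let us outline the proofs. Following \cite{Da,Or,Sr}, we resolve $V_I$ and $V_J$ by parabolically induced representations. To compute the extensions between two of those, we regard their Lie algebra homology as a sheaf on $G/P_I$. Its stalks are finite-dimensional, so that the smooth theory can be applied to each Bruhat cell. This yields a spectral sequence whose first page is (\ref{Kintro}).

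The main point is that there are no higher differentials. For this, the valuation classes and the Lie algebra classes have to be represented by cocycles for all $I$ at once, compatibly with products and restrictions. We achieve this by replacing $P_I$ with the pair $(\fkl_I,\Gamma_I)$, where $\Gamma_I\subset L_I$ is a finite extension of the extended affine Weyl group. The cohomology does not change, and it is now represented by invariant differential forms. Theorem \ref{bottomintro} follows by replacing each $\CH_I$ with a bar complex and using Schubert polynomials. Theorem \ref{seriesintro} reduces to the computation of Tor-groups over an algebra with trivial multiplication.

The paper has two parts. The first one collects what we need about reductive groups (Section \ref{s:groups}), Lie algebra cohomology (Section \ref{s:lie}) and distribution algebras (Section \ref{s:dist}). In Section \ref{s:steinberg}, we extend the resolution of $V_I$ due to Orlik and Schraen \cite{OSch} to non-split groups. The second part begins with the definition of the graded model in Section \ref{s:setup}. Sections \ref{s:bruhat} and \ref{s:parabolic} deal with induced representations, and Section \ref{s:formality} contains the formality theorem. In Section \ref{s:results}, we deduce the three theorems above and give examples.

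\subsection{Notations}
Throughout, $\BQ_p\subset K\subset E$ are finite field extensions. Vector spaces and tensor products are taken over $E$, and locally analytic means locally $K$-analytic.

An algebraic group over $K$ is written in boldface, e.g. $\bP$. Then $P=\bP(K)$ and $\fkp=\Lie(P)\otimes_KE$. We write $V^*$ for the algebraic dual of a vector space, $V'$ for the strong dual of a locally convex space, and $\pi^\vee$ for the smooth dual of a smooth representation. Smooth induction $\Ind$ and compact induction $\ind$ are not normalized.

For a locally analytic group $Q$, let $C^\an(Q)$ be the space of $E$-valued locally analytic functions and $D(Q)=C^\an(Q)'$. For admissible locally analytic representations $V_1,V_2$ of $Q$ in the sense of \cite{ST1}, we set
$$\Ext^n_Q(V_1,V_2):=\Ext^n_{D(Q)}(V_2',V_1').$$

\section{Preliminaries}\label{s:prelim}

\subsection{Reductive groups}\label{s:groups}
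Let $\bG$ be a connected reductive group over $K$. We fix a maximal split torus $\bA$ and a minimal parabolic subgroup $\bP_\emptyset\supset\bA$, with simple roots $\Delta$ and relative Weyl group $W$. A subset $I\subset\Delta$ defines $W_I\subset W$ and a standard parabolic subgroup $\bP_I=\bL_I\bU_I$. We choose $z_I\in X_*(\bA)$ with $\langle\alpha,z_I\rangle=0$ for $\alpha\in I$ and $\langle\alpha,z_I\rangle>0$ for $\alpha\in\Delta\setminus I$.

Let $\bT\supset\bA$ be a maximal torus. We assume that it splits over $E$. A Borel subgroup between $\bT_E$ and $\bP_{\emptyset,E}$ determines the absolute simple roots $\tilde\Delta$ and the simple reflections $s_a$ of the absolute Weyl group $\tilde W$. Restriction to $\bA$ gives a map $r\colon\tilde\Delta\to\Delta\cup\{0\}$ whose image contains $\Delta$. The simple roots of $\bL_{I,E}$ are the elements of $r^{-1}(I\cup\{0\})$, and we denote its Weyl group by $\tilde W_I$.

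Put $\fka_I^*:=(\fka^*)^{W_I}$. This is the span of the $K$-rational characters of $\bL_I$. If $v_\alpha\in\fka^*$ denote the fundamental weights of the relative root system, then
\begin{equation}\label{aI}
\fka_I^*=\fka_\Delta^*\oplus\bigoplus_{\alpha\notin I}Ev_\alpha.
\end{equation}

\begin{lemma}\label{invforms}
We have $(\Wedge\fka^*)^{W_I}=\Wedge\fka_I^*$.
\end{lemma}
\begin{proof}
Let $\iota$ be the contraction with $\alpha^\vee$. Then $s_\alpha\omega=\omega-\alpha\wedge\iota\omega$ and $\iota(\alpha\wedge\iota\omega)=2\iota\omega$. Hence $s_\alpha$ fixes $\omega$ if and only if $\iota\omega=0$.
\end{proof}

By \cite[Th\'eor\`eme 7.2]{BT}, the group $\bG$ contains a split connected reductive subgroup with maximal torus $\bA$ and Weyl group $W$. The $\BZ$-points of the normalizer of $\bA$ in a Chevalley model of this subgroup form a finite group $\dot W\subset G$ which maps onto $W$. Let $\dot W_I\subset\dot W$ be the preimage of $W_I$. We set
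\begin{equation}\label{Gamma}
\Gamma^0:=\{\nu(p)\mid\nu\in X_*(\bA)\},\qquad\Gamma_I:=\Gamma^0\rtimes\dot W_I\subset L_I.
\end{equation}
Then $\Gamma_J\subset\Gamma_I$ for $J\subset I$. These groups act on the affine space $\fka=X_*(\bA)\otimes E$, where $\nu(p)$ acts as translation by $\nu$ and $\dot W$ acts through $W$.

\subsection{Lie algebra cohomology}\label{s:lie}
We write $C^\bullet(\fkl,Y)$ for the standard complex of a Lie algebra $\fkl$ with coefficients in $Y$. By Cartan's formula, $\fkl$ acts on it by maps homotopic to zero, and the same holds for the homological complex. If $\fkl$ is reductive, then $(\Wedge\fkl^*)^\fkl\subset C^\bullet(\fkl,E)$ has zero differential and maps isomorphically onto the cohomology. Moreover, non-trivial simple finite-dimensional $\fkl$-modules have no cohomology (cf. \cite[Chapter V]{GHV}, \cite[Theorem 10]{HS}).

\begin{definition}\label{defH}
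For $I\subset\Delta$, let
$$\CH_I:=\Wedge\fka_I^*\otimes(\Wedge\fkl_I^*)^{\fkl_I}.$$
For $J\subset I$, the \textit{restriction map} $\CH_I\to\CH_J$ is the homomorphism of graded-commutative algebras induced by $\fka_I^*\subset\fka_J^*$ and $\fkl_J\subset\fkl_I$.
\end{definition}

One has $\CH_I\cong\Ext^*_{L_I}(E,E)$. This goes back to Casselman and Wigner \cite{CW} and is a special case of Proposition \ref{model} below.

Let $R=E[\fkt]$ and let $\fkm_I$ be the ideal of elements of positive degree in the polynomial ring $R^{\tilde W_I}=E[\fkl_I]^{\fkl_I}$. The Cartan map sends an invariant symmetric form $f$ of degree $m$ on $\fkl_I$ to the antisymmetrization of $f(x_1,[x_2,x_3],\ldots,[x_{2m-2},x_{2m-1}])$. It induces an isomorphism of algebras $\Wedge(\fkm_I/\fkm_I^2)\cong(\Wedge\fkl_I^*)^{\fkl_I}$ (cf. \cite[Chapters V and VI]{GHV}), and it visibly commutes with restriction to subalgebras. Hence
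\begin{equation}\label{Hexplicit}
\CH_I\cong\Wedge\big(\fka_I^*\oplus\fkm_I/\fkm_I^2\big),
\end{equation}
where $\fka_I^*$ has degree $1$ and a polynomial of degree $m$ has degree $2m-1$. The restriction maps are induced by $\fka_I^*\subset\fka_J^*$ and $\fkm_I\subset\fkm_J$.

\subsection{Distribution algebras}\label{s:dist}
Let $Q$ be the group of $K$-points of a linear algebraic group. For a smooth representation $\pi$ of $Q$, let $H^a_\infty(Q,\pi)$ denote $\Ext^a(E,\pi)$ in the category of smooth representations.

Let $D^\infty(Q)=D(Q)/D(Q)\fkq$ be the algebra of smooth distributions. For a $D^\infty(Q)$-module $Y$, put $Y^\sm:=\bigcup e_UY$, where $e_U$ is the normalized Haar measure of a compact open subgroup $U$. The modules $D^\infty(Q)e_U=E[Q/U]$ are projective both over $D^\infty(Q)$ and as smooth representations. Resolving $E$ by sums of them gives $\Ext^a_{D^\infty(Q)}(E,Y)=H^a_\infty(Q,Y^\sm)$.

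By \cite[Proposition 3.1]{ST2}, the standard complex $D(Q)\otimes\Wedge^\bullet\fkq$ is a resolution of $D^\infty(Q)$. If $F$ is a finite-dimensional locally analytic representation, then $F\otimes-$ and $\Hom(F,-)$ are adjoint exact endofunctors of the category of $D(Q)$-modules (cf. \cite[Appendix to Section 3]{ST2}). Change of rings therefore gives, for every $D(Q)$-module $Y$, a spectral sequence
\begin{equation}\label{spectral}
E_2^{a,b}=H^a_\infty\big(Q,H^b(\fkq,\Hom(F,Y))^\sm\big)\Rightarrow\Ext^{a+b}_{D(Q)}(F,Y)
\end{equation}
(cf. \cite[Section 3]{ST2}, \cite[Section 4.5]{BQ}). The action on $H^b(\fkq,-)$ comes from the diagonal action on the standard complex.

In the next lemma, $Q$ acts on $C^\an(G)$ by right translation. Thus $\Hom_Q(F,C^\an(G))$ is the locally analytic induction of $F'$.

\begin{lemma}[cf. {\cite[Section 6]{ST2}}]\label{shapiro}
Let $\bQ\subset\bG$ be parabolic and $F$ a finite-dimensional locally analytic representation of $Q$. Then
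$$D(G)\otimes_{D(Q)}F=\Hom_Q(F,C^\an(G))'\quad\text{and}\quad\Tor_i^{D(Q)}(D(G),F)=0\text{ for }i>0.$$
\end{lemma}
\begin{proof}
Choose a compact open subgroup $G_0$ with $G=G_0Q$ and put $Q_0=G_0\cap Q$. The ring $D(Q)$ is free over $D(Q_0)$, and $D(G)=D(G_0)\otimes_{D(Q_0)}D(Q)$ by \cite[Lemma 6.1]{ST2}. So we may replace $(G,Q)$ by $(G_0,Q_0)$.

The complex $D(G_0)\otimes\Wedge^\bullet\fkq\otimes F$ is dual to the de Rham complex along the fibres of $G_0\to G_0/Q_0$ with values in $F'$. The latter is exact in positive degrees by the Poincar\'e lemma, and hence strict. So $D(G_0)\otimes^{\mathbb L}_{U(\fkq)}F$ is the dual of $\Hom_\fkq(F,C^\an(G_0))$, placed in degree zero. The same holds with $Q_0$ in place of $G_0$. It follows that
$$D(G_0)\otimes^{\mathbb L}_{D(Q_0)}\big(D(Q_0)\otimes_{U(\fkq)}F\big)=\Hom_\fkq(F,C^\an(G_0))'.$$
The group $Q_0$ acts smoothly on $\Hom_\fkq(F,C^\an(Q_0))$ and on $\Hom_\fkq(F,C^\an(G_0))$. Averaging over it cuts out the direct summand $F$ of $D(Q_0)\otimes_{U(\fkq)}F$ and the corresponding summand $\Hom_{Q_0}(F,C^\an(G_0))'$ of the right hand side.
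\end{proof}

The following argument with modulus characters is the one used in \cite{Da,Or}.

\begin{lemma}\label{modulus}
Let $\bQ,\bQ'$ be parabolic subgroups containing $\bA$ with $\bQ\not\subset\bQ'$, and let $\bQ_1=\bQ\cap\bQ'$. Let $\sigma$ be a finite-dimensional smooth representation of $Q_1$ on which $A$ acts trivially. Then $H^a_\infty\big(Q,(\ind_{Q_1}^Q\sigma)^\vee\big)=0$ for all $a$.
\end{lemma}
\begin{proof}
Let $\chi$ be the $K$-rational character $\det(\fkq/\fkq_1)$ of $\bQ_1$. We have $(\ind_{Q_1}^Q\sigma)^\vee=\Ind_{Q_1}^Q(\tau^\vee)$ with $\tau=\sigma\otimes|\chi|^{\pm1}$ (cf. \cite[2.25]{BZ}). The group $\bQ_1$ is connected and has a Levi decomposition $\bM\ltimes\bU$ with $\bA\subset\bM$. Smooth induction and $U$-coinvariants are exact, so the groups in question are the smooth Ext-groups
$$\Ext^a_{Q_1}(E,\tau^\vee)=\Ext^a_{Q_1}(\tau,E)=\Ext^a_M(\tau_U,E).$$
Some cocharacter of $\bA$ has only negative weights on $\fkg/\fkq'$, which contains $\fkq/\fkq_1\ne0$. Hence $\chi$ is non-trivial on $\bM$, and therefore on the maximal split central torus of $\bM$. This torus lies in $\bA$. Consequently, some central element of $M$ acts on $\tau_U$ by a scalar different from $1$, and the Ext-groups vanish.
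\end{proof}

\subsection{Generalized Steinberg representations}\label{s:steinberg}
We fix a dominant weight $\lambda\in X^*(\bT_E)$. Let $F_I$ be the irreducible algebraic representation of $\bL_{I,E}$ of highest weight $\lambda$, inflated to $\bP_{I,E}$. We realize it as $F_\Delta^{\bU_I}$. For $J\subset I$, the cocharacter $z_J$ has weights $\le\langle\lambda,z_J\rangle$ on $F_I$, and the top weight space is $F_J$. Let
$$i_I:=\Hom_{P_I}(F_I,C^\an(G)),\qquad X_I:=i_I'=D(G)\otimes_{D(P_I)}F_I.$$
The representations $i_I$ are admissible. Restriction to $F_J\subset F_I$ gives embeddings $i_I\hookrightarrow i_J$ for $J\subset I$.

\begin{definition}[cf. \cite{OSch}]\label{steinberg}
The \textit{locally analytic generalized Steinberg representation} of weight $\lambda$ attached to $I\subset\Delta$ is
$$V_I:=i_I\Big/\sum_{\Theta\supsetneq I}i_\Theta.$$
\end{definition}

For split groups, the next result is \cite[Theorem 4.2]{OSch}. Our proof for general $\bG$ uses the same two tools as loc. cit., namely the BGG resolution and the functors of Orlik and Strauch \cite{OSt}.

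\begin{proposition}\label{tits}
The following complex, with the signs of a Koszul complex, is exact:
$$0\to i_\Delta\to\bigoplus_{\substack{I\subset\Theta\subset\Delta\\|\Delta\setminus\Theta|=1}}i_\Theta\to\ldots\to\bigoplus_{\substack{I\subset\Theta\subset\Delta\\|\Theta\setminus I|=1}}i_\Theta\to i_I\to V_I\to0.$$
\end{proposition}
\begin{proof}
\textit{Step 1.} Let $\CO^\Theta$ be the category of finitely generated $U(\fkg)$-modules on which the action of $\fkp_\Theta$ integrates to an algebraic action of $\bP_{\Theta,E}$. It is closed under subquotients. For $M\in\CO^\Theta$, put
$$\CF_\Theta(M):=\Hom_{\fkg,P_\Theta}(M,C^\an(G)).$$
This is the space of global sections of a $G$-equivariant sheaf on $G/P_\Theta$. Let $C_1$ be the space of germs of locally analytic functions at $1\in G$. The stalk of the sheaf at the base point maps isomorphically onto $\Hom_\fkg(M,C_1)$. Indeed, both are left exact in $M$, so we may assume that $M=U(\fkg)\otimes_{U(\fkp_\Theta)}F$ with $\dim F<\infty$. Then both consist of the germs of $F'$-valued functions on the opposite unipotent radical.

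The dual of $C_1$ is the Arens--Michael envelope $\widehat U(\fkg)$, which is a Fr\'echet--Stein algebra and flat over $U(\fkg)$ (cf. \cite[Section 1]{Ko}, \cite{Sm}). If $M_\bullet\to M$ is a resolution by free modules of finite rank, then $\widehat U(\fkg)\otimes_{U(\fkg)}M_\bullet$ is thus strict and exact in positive degrees. The same follows for its dual $\Hom_\fkg(M_\bullet,C_1)$. So $\Hom_\fkg(-,C_1)$ is exact on $\CO^\Theta$. Taking global sections on a profinite set is exact, and hence $\CF_\Theta$ is exact.

\textit{Step 2.} Let $M_\Theta:=U(\fkg)\otimes_{U(\fkp_\Theta)}F_\Theta$, so that $i_\Theta=\CF_\Theta(M_\Theta)$. These modules form a commutative cube with maps $M_\Theta\to M_{\Theta'}$ for $\Theta\subset\Theta'$. We claim:
\begin{itemize}
\item[$(*)$] For $\Theta_0\subset\Theta_1$, the total complex $M_{\Theta_0}\to\ldots\to M_{\Theta_1}$ of the face $\Theta_0\subset\Theta\subset\Theta_1$, starting in degree $0$, is exact in positive degrees.
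\end{itemize}
Consider the BGG resolution of $F_\Delta$, with the Verma module $M(w\cdot\lambda)$ in degree $-l(w)$ (cf. \cite[Chapter 6]{Hu}). The terms with $w\in\tilde W_\Theta$ form a subcomplex. It is induced from the BGG resolution of $F_\Theta$, so it resolves $M_\Theta$. Substitute these resolutions into the face. For $w\in\tilde W_{\Theta_1}$, let $\Theta(w)$ be the smallest set with $w\in\tilde W_{\Theta(w)}$. We have $|\Theta(w)|\le l(w)$. The copies of $M(w\cdot\lambda)$ form a constant cube over $\Theta_0\cup\Theta(w)\subset\Theta\subset\Theta_1$. It is acyclic unless $\Theta_0\cup\Theta(w)=\Theta_1$, and then it lies in total degree $|\Theta_1\setminus\Theta_0|-l(w)\le0$. This proves $(*)$.

Call a cube indexed by $I\subset\Theta\subset\Delta$ \textit{elementary} if, for some $\Theta_1$, it is constant on $\{\Theta\subset\Theta_1\}$ and zero elsewhere. Every cube $(N_\Theta)$ satisfying $(*)$ has a finite filtration with elementary subquotients. To see this, pick $\alpha\in\Delta\setminus I$. The edges are surjective by $(*)$, so there is an exact sequence of cubes
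$$0\to\big(\Ker(N_\Theta\to N_{\Theta\cup\{\alpha\}})\big)_\Theta\to(N_\Theta)_\Theta\to(N_{\Theta\cup\{\alpha\}})_\Theta\to0.$$
The first cube vanishes for $\alpha\in\Theta$, and the last one is constant in the direction of $\alpha$. Both satisfy $(*)$ on the face $\alpha\notin\Theta$. We conclude by induction on the dimension of the cube.

\textit{Step 3.} Filter $(M_\Theta)$ in this way. The value $N$ of an elementary subquotient is a subquotient of $M_{\Theta_1}$, so $N\in\CO^{\Theta_1}$. By Step 1, it suffices to show that the total complex
$$0\to\CF_{\Theta_1}(N)\to\ldots\to\CF_I(N)$$
is exact except at its last term. The description of the stalks shows that the sheaf attached to $N$ on $G/P_\Theta$ is the inverse image of the one on $G/P_{\Theta_1}$. So our complex consists of the global sections of a complex of equivariant sheaves on $G/P_{\Theta_1}$, whose stalk at the base point is
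$$\Hom_\fkg(N,C_1)\otimes\big[C^\infty(P_{\Theta_1}/P_{\Theta_1})\to\ldots\to C^\infty(P_{\Theta_1}/P_I)\big].$$
The second factor is the standard resolution of a smooth generalized Steinberg representation of $L_{\Theta_1}$ (cf. \cite{Or,Da}).
\end{proof}

Morphisms of admissible representations are strict. Passing to duals, we get a quasi-isomorphism
\begin{equation}\label{dualtits}
V_I'\simeq\Big[X_I\to\bigoplus_{\alpha\notin I}X_{I\cup\{\alpha\}}\to\ldots\to X_\Delta\Big]
\end{equation}
with $X_I$ in degree $0$. In particular, the $V_I'$ and the $X_I$ generate the same full triangulated subcategory $\cD_\lambda$ of the derived category of $D(G)$-modules.

\section{Cohomological computations}\label{s:comp}

\subsection{Setup}\label{s:setup}
Fix a total order on $\Delta$. Let $\varepsilon_\alpha$, $\alpha\in\Delta$, be anticommuting variables of degree $1$, and let $\varepsilon_S$ be their ordered product over $S\subset\Delta$. For $\Sigma\subset\Delta$, we set
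$$\CK_\Sigma:=\bigoplus_{S\subset\Sigma}\varepsilon_S\CH_{\Delta\setminus S},\qquad d(x):=\sum_{\alpha\in\Sigma}\varepsilon_\alpha x.$$
Here the product of $\varepsilon_Sh$ and $\varepsilon_{S'}h'$ is $(-1)^{|S'|\deg h}\varepsilon_S\varepsilon_{S'}hh'$, where $h$ and $h'$ are restricted to $\CH_{\Delta\setminus(S\cup S')}$. For disjoint $\Sigma,\Sigma'$, this defines a map of complexes
\begin{equation}\label{product}
\CK_\Sigma\otimes\CK_{\Sigma'}\longrightarrow\CK_{\Sigma\sqcup\Sigma'}.
\end{equation}

We regard each $\CH_\Theta$ as a dg algebra with zero differential. An \textit{$\CH$-module} $N$ is a family of dg $\CH_\Theta$-modules $N_\Theta$, $\Theta\subset\Delta$, with transitive $\CH_{\Theta'}$-linear chain maps $N_{\Theta'}\to N_\Theta$ for $\Theta\subset\Theta'$. Equivalently, it is a dg module over the finite-dimensional graded matrix algebra $\bigoplus_{\Theta\subset\Theta'}\CH_\Theta$. Let $\cD(\CH)$ be the derived category of $\CH$-modules.

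Let $\CP_I$ be the $\CH$-module with entries $\CH_\Theta$ for $\Theta\subset I$ and $0$ otherwise. Then
\begin{equation}\label{yoneda}
\Hom^\bullet(\CP_I,N)=N_I.
\end{equation}
So morphisms in $\cD(\CH)$ out of a finite complex of modules $\CP_I$ are computed by the Hom-complex. For the entrywise tensor product over $\CH_\Theta$, the unit is $\CP_\Delta$, and $\CP_I\otimes\CP_J=\CP_{I\cap J}$. We put
$$\CQ_\Sigma:=\bigotimes_{\alpha\in\Sigma}\big[\CP_{\Delta\setminus\{\alpha\}}\to\CP_\Delta\big],\qquad\CS_I:=\CQ_{\Delta\setminus I}\big[-|\Delta\setminus I|\big],$$
where each factor is placed in degrees $-1,0$. Thus $\CS_I$ is isomorphic to the total complex of $\CP_I\to\bigoplus_{\alpha\notin I}\CP_{I\cup\{\alpha\}}\to\ldots\to\CP_\Delta$, in analogy with (\ref{dualtits}). By (\ref{yoneda}), we have
\begin{equation}\label{KasHom}
\Hom^\bullet(\CQ_\Sigma,\CP_\Delta)\cong\CK_\Sigma,
\end{equation}
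and (\ref{product}) corresponds to the tensor product of morphisms.

\subsection{The Bruhat stratification}\label{s:bruhat}
In this subsection, we fix $I,J\subset\Delta$ and write $Q=P_J$. The standard complex
$$C_\bullet:=\Wedge^\bullet\fkq\otimes F_J\otimes i_I$$
computes $\pi_b:=H_b(\fkq,F_J\otimes i_I)$. Its terms are locally analytic $Q$-representations of compact type, and its dual is $C^\bullet(\fkq,\Hom(F_J,X_I))$.

Since $\fkq$ acts by differential operators, $C_\bullet$ is the complex of global sections of a complex $\sC_\bullet$ of $Q$-equivariant sheaves on the profinite set $G/P_I$. Let $\sM_b$ be its homology sheaves, so that $\pi_b=\sM_b(G/P_I)$. By the Bruhat decomposition, $Q$ has finitely many orbits on $G/P_I$. They are locally closed, and each contains a point $x=wP_I$ with $w\in\dot W$. Such a point is fixed by $A$.

\begin{lemma}\label{germs}
Let $x=wP_I$, and let $\nu\in X_*(\bA)$ have only negative weights on the tangent space at $x$. Then the subcomplex $\sC^0_{\bullet,x}\subset\sC_{\bullet,x}$ of vectors of $\nu$-weight zero is finite-dimensional, and its inclusion is a quasi-isomorphism. In particular, $\sM_{b,x}$ is finite-dimensional and $A$ acts trivially on it.
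\end{lemma}
\begin{proof}
We use exponential coordinates on the $w$-translate of the big cell. They identify $\sC_{b,x}$, compatibly with $A$, with the space of convergent power series on the tangent space with coefficients in a finite-dimensional algebraic representation of $\bA$. The coordinates can be chosen as eigenvectors of positive $\nu$-weight. Hence $\sC^0_{b,x}$ is finite-dimensional.

Let $\theta=d\nu(1)\in\fkq$. It multiplies a monomial of degree $n$, whose coefficient is a weight vector, by an integer $m$ of archimedean size $O(n+1)$. If $m\ne0$, then $|m^{-1}|_p=O(n+1)$ as well. So division by these integers preserves convergence. Thus $\sC_{\bullet,x}=\sC^0_{\bullet,x}\oplus\theta\sC_{\bullet,x}$, and $\theta$ is invertible on the second summand. This summand is acyclic because $\theta$ is homotopic to zero.

For the last assertion, take $\nu=w(z_I)$. We find that $\sM_{b,x}$ is a finite-dimensional algebraic representation of $\bA$. It is trivial since $\fka\subset\fkq$ acts by zero.
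\end{proof}

\begin{lemma}\label{strict}
The representation $\pi_b$ of $Q$ is smooth. It has a finite filtration with one subquotient $\ind_{Q_x}^Q\sM_{b,x}$ for each orbit $Qx$, where $Q_x$ is the stabilizer of $x$. Moreover,
$$H^b\big(\fkq,\Hom(F_J,X_I)\big)^\sm=\pi_b^\vee.$$
\end{lemma}
\begin{proof}
Let $c\in C_b$ be a cycle. It is a locally analytic vector. So for all small $\xi\in\Lie(Q)$, the series $c_\xi=\sum_{n\ge1}\xi^{n-1}c/n!$ converges to a cycle, and $\exp(\xi)c-c=\xi c_\xi$. By Cartan's formula, this is a boundary. Hence $\pi_b$ is smooth.

Filter $G/P_I$ by open unions of orbits. The resulting subquotients of $\pi_b$ are the spaces of compactly supported sections of $\sM_b$ on the orbits. They are the compact inductions of the stalks by \cite[Proposition 2.23]{BZ}. Together with Lemma \ref{germs}, this shows that $\pi_b$ has countable dimension.

Let $Z_b\subset C_b$ be the closed subspace of cycles. Choose a complement $Z\subset Z_b$ of the boundaries, and give it the finest locally convex topology. Then $C_{b+1}/Z_{b+1}\oplus Z\to Z_b$ is a continuous bijection of spaces of compact type. It is a topological isomorphism by the open mapping theorem \cite[Proposition 8.8]{S}. So $C_\bullet$ is strict and $\pi_b$ carries the finest locally convex topology. Therefore the dual complex has cohomology $\pi_b'=\pi_b^*$, whose smooth part is $\pi_b^\vee$.
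\end{proof}

Statements of the following kind are the starting point of \cite{Sr,Di,Ge,Q} in the cases considered there.

\begin{proposition}\label{cells}
If $J\not\subset I$, then $\Ext^n_{D(P_J)}(F_J,X_I)=0$ for all $n$. If $J\subset I$, then $F_I\to X_I$ induces isomorphisms
$$\Ext^n_{D(P_J)}(F_J,F_I)\xrightarrow{\ \sim\ }\Ext^n_{D(P_J)}(F_J,X_I).$$
\end{proposition}
\begin{proof}
By Lemma \ref{strict}, the spectral sequence (\ref{spectral}) has $E_2^{a,b}=H^a_\infty(Q,\pi_b^\vee)$. By Lemmas \ref{germs} and \ref{modulus}, the subquotient of $\pi_b$ attached to $wP_I$ does not contribute unless $\bP_J\subset w\bP_Iw^{-1}$. This inclusion holds only if $J\subset I$ and $wP_I$ is the base point $x_0$. The first assertion follows.

Let $J\subset I$. Then $\{x_0\}$ is a closed orbit, and $E_2^{a,b}=H^a_\infty(Q,\sM_{b,x_0}^\vee)$. The map $F_I\to X_I$ is dual to evaluation at $1\in G$. It remains to show that the evaluation map
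$$\sC_{\bullet,x_0}\longrightarrow\Wedge^\bullet\fkq\otimes F_J\otimes F_I'$$
is a quasi-isomorphism. Apply Lemma \ref{germs} with $\nu=z_J$. The weights of $z_J$ are non-negative on $\Wedge^\bullet\fkq\otimes F_J\otimes F_I'$ and positive on the coordinates. So a power series of weight zero is constant, and evaluation is bijective on the parts of weight zero. These parts compute the homology of both sides.
\end{proof}

\subsection{Cohomology of parabolic subgroups}\label{s:parabolic}
Let $\Omega^\bullet=E[\fka]\otimes\Wedge^\bullet\fka^*$ be the algebraic de Rham complex of the affine space $\fka$. It is a resolution of $E$ by $\Gamma_\Delta$-modules (cf. (\ref{Gamma})). As in Sullivan's theory \cite{Su}, polynomial forms will serve as strictly commutative cochains.

The smash product $D_J:=U(\fkl_J)\rtimes\Gamma_J$ maps to $D(P_J)$. For a $D_J$-module $Y$, we set
$$C_J(Y):=\Tot C^\bullet\big(\Gamma_J,\ \Omega^\bullet\otimes C^\bullet(\fkl_J,Y)\big),$$
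where $C^\bullet(\Gamma_J,-)$ denotes the cochains of the abstract group $\Gamma_J$. This functor is exact. If $Y$ is injective, then it is injective over $U(\fkl_J)$, and $Y^{\fkl_J}$ is injective over $\Gamma_J$. It follows that
$$H^n(C_J(Y))=\Ext^n_{D_J}(E,Y).$$
The algebra $\CH_J$ consists of closed $\Gamma_J$-invariant elements of the graded-commutative dg algebra $\Omega^\bullet\otimes\Wedge^\bullet\fkl_J^*$. Multiplication on the values of cochains, with the usual signs, makes $C_J(Y)$ a dg $\CH_J$-module.

\begin{proposition}\label{model}
Let $J\subset I$ and $Y=\Hom(F_J,F_I)$, and let $\iota\in Y$ be the inclusion.
\begin{enumerate}
\item[i)] The map $\CH_J\to C_J(Y)$, $h\mapsto h\iota$, is a quasi-isomorphism.
\item[ii)] The restriction map $\Ext^n_{D(P_J)}(F_J,F_I)=\Ext^n_{D(P_J)}(E,Y)\to\Ext^n_{D_J}(E,Y)$ is bijective for all $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
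The weights of $z_J$ on $Y$ and on $\Wedge\fkp_J^*$ are non-positive. The parts of weight zero are $\End(F_J)$ and $\Wedge\fkl_J^*$. So $C^\bullet(\fkp_J,Y)$ and $C^\bullet(\fkl_J,Y)$ have the same part of weight zero, namely $C^\bullet(\fkl_J,\End(F_J))$, and their other weight spaces are acyclic. The $\fkl_J$-module $\End(F_J)$ is semisimple with invariants $E\iota$. By Section \ref{s:lie}, we get $\Gamma_J$-equivariant quasi-isomorphisms
\begin{equation}\label{lieqis}
C^\bullet(\fkp_J,Y)\longrightarrow C^\bullet(\fkl_J,Y)\longleftarrow(\Wedge\fkl_J^*)^{\fkl_J}\cdot\iota.
\end{equation}

i) The operator $f(x)\mapsto f(x+1)-f(x)$ on $E[x]$ is surjective with kernel $E$. Hence $H^*(\Gamma^0,E[\fka])=E$, and $\Wedge\fka^*\to\Tot C^\bullet(\Gamma^0,\Omega^\bullet)$ is a quasi-isomorphism. The group $\Gamma_J/\Gamma^0$ is finite. So $\Wedge\fka_J^*\to\Tot C^\bullet(\Gamma_J,\Omega^\bullet)$ is a quasi-isomorphism by Lemma \ref{invforms}. Now use the second map in (\ref{lieqis}).

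ii) Restriction maps the spectral sequence (\ref{spectral}) to the analogous one for $D_J$. On the second page, it is
$$H^a_\infty\big(P_J,H^b(\fkp_J,Y)\big)\longrightarrow H^a\big(\Gamma_J,H^b(\fkl_J,Y)\big).$$
The coefficients agree by (\ref{lieqis}). The action of $P_J$ on them is algebraic with zero derivative, hence trivial. We are reduced to $H^*_\infty(P_J,E)\to H^*(\Gamma_J,E)$, which is a homomorphism of algebras.

The source equals $H^*_\infty(L_J,E)$. This is the exterior algebra on the space of smooth homomorphisms $L_J\to E$ (cf. \cite[X.2.6]{BW}, \cite{Or}), and that space is spanned by the valuations of the $K$-rational characters. The target is $H^*(\Gamma^0,E)^{W_J}=\Wedge\fka_J^*$ by Lemma \ref{invforms}. The map is bijective in degree one, and hence in all degrees.
\end{proof}

\subsection{Formality}\label{s:formality}

\begin{theorem}\label{formality}
There is a fully faithful triangulated functor $\cD_\lambda\to\cD(\CH)$ which sends $X_I$ to $\CP_I$ and $V_I'$ to $\CS_I$, up to isomorphism, for all $I\subset\Delta$.
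\end{theorem}
\begin{proof}
We compare both categories with a third one. Let $\CA$ be the abelian category of families $M=(M_\Theta)_{\Theta\subset\Delta}$, where $M_\Theta$ is a $D(P_\Theta)$-module, with transitive $D(P_\Theta)$-linear maps $M_{\Theta'}\to M_\Theta$ for $\Theta\subset\Theta'$. For a $D(P_J)$-module $N$, let $N^{[J]}\in\CA$ have entries $N$ for $\Theta\subset J$ and $0$ otherwise. The exact functor $N\mapsto N^{[J]}$ is left adjoint to the exact functor $M\mapsto M_J$. So it preserves projectives, $\CA$ has enough projectives, and
\begin{equation}\label{extA}
\Ext^n_\CA(N^{[J]},M)=\Ext^n_{D(P_J)}(N,M_J).
\end{equation}
Put $\CT_I:=F_I^{[I]}$. The inclusions $F_J\subset F_I$ give maps $\CT_J\to\CT_I$ for $J\subset I$, and hence complexes
\begin{equation}\label{Tcomplex}
\CT_I\to\bigoplus_{\alpha\notin I}\CT_{I\cup\{\alpha\}}\to\ldots\to\CT_\Delta.
\end{equation}
Let $\CT$ be the full triangulated subcategory of the bounded derived category of $\CA$ generated by the $\CT_I$. Recall that a triangulated functor on $\CT$ is fully faithful as soon as it is bijective on the groups $\Ext^n_\CA(\CT_J,\CT_I)$.

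\textit{Step 1.} A $D(G)$-module $Y$ defines a constant family $\underline Y\in\CA$. The exact functor $Y\mapsto\underline Y$ has a left adjoint $\Phi$, given by the coequalizer of
$$\bigoplus_{\Theta\subset\Theta'}D(G)\otimes_{D(P_\Theta)}M_{\Theta'}\rightrightarrows\bigoplus_\Theta D(G)\otimes_{D(P_\Theta)}M_\Theta.$$
Composing adjoints, we see that $\Phi(N^{[J]})=D(G)\otimes_{D(P_J)}N$, and similarly for the left derived functors. By Lemma \ref{shapiro}, the object $\CT_I$ is $\Phi$-acyclic with $\Phi(\CT_I)=X_I$. So $\mathbb L\Phi$ sends (\ref{Tcomplex}) to (\ref{dualtits}). By adjunction and (\ref{extA}), the map
$$\Ext^n_\CA(\CT_J,\CT_I)\longrightarrow\Ext^n_{D(G)}(X_J,X_I)=\Ext^n_\CA(\CT_J,\underline{X_I})$$
is obtained by applying $\Ext^n_{D(P_J)}(F_J,-)$ to $(\CT_I)_J\to X_I$. The source $(\CT_I)_J$ is $F_I$ for $J\subset I$ and zero otherwise. Thus the map is bijective by Proposition \ref{cells}, and $\mathbb L\Phi\colon\CT\to\cD_\lambda$ is an equivalence.

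\textit{Step 2.} For $M\in\CA$, put
$$\Psi(M)_\Theta:=C_\Theta\big(\Hom(F_\Theta,M_\Theta)\big).$$
Let $\Theta\subset\Theta'$. The inclusions $\Gamma_\Theta\subset\Gamma_{\Theta'}$, $\fkl_\Theta\subset\fkl_{\Theta'}$, $F_\Theta\subset F_{\Theta'}$ and the map $M_{\Theta'}\to M_\Theta$ induce a chain map $\Psi(M)_{\Theta'}\to\Psi(M)_\Theta$. These maps are transitive. They are $\CH_{\Theta'}$-linear on the level of cochains, because the same complex $\Omega^\bullet$ is used for all $\Theta$. So $\Psi$ is an exact functor from $\CA$ to $\CH$-modules. By taking total complexes, it extends to a triangulated functor from the bounded derived category of $\CA$ to $\cD(\CH)$.

By (\ref{yoneda}), the cocycle $\mathrm{id}_{F_I}\in\Psi(\CT_I)_I$ defines a map $\CP_I\to\Psi(\CT_I)$. It is a quasi-isomorphism by Proposition \ref{model} i). For $J\subset I$, the two composites from $\CP_J$ to $\Psi(\CT_I)$, through $\CP_I$ and through $\Psi(\CT_J)$, are equal: both correspond to the inclusion $F_J\subset F_I$. Therefore $\Psi$ sends (\ref{Tcomplex}) to an object isomorphic to $\CS_I$.

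Finally, for $M\in\CA$ consider the maps induced by $\Psi$,
$$\Ext^n_\CA(\CT_J,M)\longrightarrow\Hom_{\cD(\CH)}(\CP_J,\Psi(M)[n])=\Ext^n_{D_J}\big(E,\Hom(F_J,M_J)\big).$$
They form a morphism of $\delta$-functors in $M$. So do the restriction maps along $D_J\to D(P_J)$, in view of (\ref{extA}). The two morphisms agree for $n=0$. As the source is a universal $\delta$-functor, they agree for all $n$. Take $M=\CT_I$. If $J\not\subset I$, both sides vanish. If $J\subset I$, the map is bijective by Proposition \ref{model} ii). Hence $\Psi$ is fully faithful on $\CT$, and $\Psi\circ(\mathbb L\Phi)^{-1}$ is the desired functor.
\end{proof}

\subsection{Results}\label{s:results}

\begin{theorem}\label{main}
For all $I,J\subset\Delta$ and $n\in\BZ$, there is an isomorphism
$$\Ext^n_G(V_I,V_J)\cong H^{n+|I|-|J|}(\CK_{I\setminus J}).$$
For $J'\subset J\subset I$, the Yoneda product
$$\Ext^n_G(V_I,V_J)\otimes\Ext^{n'}_G(V_J,V_{J'})\longrightarrow\Ext^{n+n'}_G(V_I,V_{J'})$$
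is induced by (\ref{product}), up to a sign which depends only on $I,J,J',n,n'$.
\end{theorem}
\begin{proof}
By Theorem \ref{formality}, we have
$$\Ext^n_G(V_I,V_J)=\Hom_{\cD(\CH)}(\CS_J,\CS_I[n])=H^{n+|I|-|J|}\big(\Hom^\bullet(\CQ_{\Delta\setminus J},\CQ_{\Delta\setminus I})\big).$$
The entry at $\Theta$ of $[\CP_{\Delta\setminus\{\alpha\}}\to\CP_\Delta]$ is $\CH_\Theta$ if $\alpha\in\Theta$, and contractible otherwise. Hence $\CQ_{\Delta\setminus I}$ is a resolution of the quotient $\overline\CP$ of $\CP_\Delta$ with entries $\CH_\Theta$ for $\Theta\supset\Delta\setminus I$ and $0$ otherwise. By (\ref{yoneda}),
$$\Hom^\bullet(\CQ_{\Delta\setminus J},\overline\CP)=\bigoplus_{S\subset\Delta\setminus J}\varepsilon_S\overline\CP_{\Delta\setminus S}=\CK_{I\setminus J},$$
since $\overline\CP_{\Delta\setminus S}$ vanishes unless $S\subset I$. This proves the first assertion.

Let $J\subset I$, and view a cocycle $x\in\CK_{I\setminus J}$ as a map $\CQ_{I\setminus J}\to\CP_\Delta$ by (\ref{KasHom}). The corresponding extension class is represented, up to sign, by
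$$x\otimes\mathrm{id}\colon\CQ_{\Delta\setminus J}=\CQ_{I\setminus J}\otimes\CQ_{\Delta\setminus I}\longrightarrow\CQ_{\Delta\setminus I},$$
as one sees by composing with $\CQ_{\Delta\setminus I}\to\overline\CP$. For a cocycle $x'\in\CK_{J\setminus J'}$, we have $(x\otimes\mathrm{id})\circ(x'\otimes\mathrm{id})=\pm(x\otimes x')\otimes\mathrm{id}$ with the Koszul sign. This is the second assertion.
\end{proof}

In particular, the Ext-groups are finite-dimensional and independent of $\lambda$. Up to a shift of degree, they depend only on $I\setminus J$. We turn to the lowest degree. Recall the ring $\CR$ from (\ref{Rring}).

\begin{theorem}\label{bottom}
We have $\Ext^n_G(V_I,V_J)=0$ for $n<\delta(I,J)$, and $\Ext_G^{\delta(I,J)}(V_I,V_J)\cong\CR_{I\setminus J}$. For $J'\subset J\subset I$, the Yoneda product corresponds to the multiplication $\CR_{I\setminus J}\otimes\CR_{J\setminus J'}\to\CR_{I\setminus J'}$, up to a sign which depends only on $I,J,J'$.
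\end{theorem}
\begin{proof}
Note that $\delta(I,J)+|I|-|J|=2|I\setminus J|$. By Theorem \ref{main}, we have to compute $H^n(\CK_\Sigma)$ for $n\le2|\Sigma|$, together with the products.

\textit{Step 1.} Let
$$\CB_\Theta:=\Wedge\fka_\Theta^*\otimes\bigoplus_{s\ge0}\fkm_\Theta^{\otimes s}.$$
The second factor is the reduced bar complex of $R^{\tilde W_\Theta}$, with the shuffle product and the differential
$$[f_1|\ldots|f_s]\longmapsto\sum_{i=1}^{s-1}(-1)^i[f_1|\ldots|f_if_{i+1}|\ldots|f_s].$$
We give $[f_1|\ldots|f_s]$ the degree $\sum_i(2\deg f_i-1)$, so that the differential has degree $1$. The Tor-algebra of a polynomial ring is the exterior algebra on its indecomposables. Hence $[f_1|\ldots|f_s]\mapsto\frac1{s!}f_1\wedge\ldots\wedge f_s$ defines, by (\ref{Hexplicit}), a quasi-isomorphism of dg algebras $\CB_\Theta\to\CH_\Theta$. It carries the inclusions $\CB_{\Theta'}\subset\CB_\Theta$, $\Theta\subset\Theta'$, to the restriction maps. We may therefore replace $\CH_\Theta$ by $\CB_\Theta$ in the definition of $\CK_\Sigma$ and of (\ref{product}).

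\textit{Step 2.} Let $\partial_a=(1-s_a)/a$, $a\in\tilde\Delta$, be the divided difference operators on $R$. By \cite{BGG}, the ring $R$ has a basis $(\sigma_w)_{w\in\tilde W}$ over $R^{\tilde W}$, with $\sigma_w$ homogeneous of degree $l(w)$, such that $\sigma_1=1$ and
$$\partial_a\sigma_w=\begin{cases}\sigma_{ws_a}&\text{if }l(ws_a)<l(w),\\0&\text{else.}\end{cases}$$
Let $g$ run through a homogeneous basis of $R^{\tilde W}$ containing $1$. The products $g\sigma_w$ form a basis of $R$. We define the \textit{support} of $g\sigma_w$ as $\{r(a)\mid l(ws_a)<l(w)\}\subset\Delta\cup\{0\}$. It has at most $l(w)$ elements. The kernel of $\partial_a$ is the ring of $s_a$-invariants. So, for $S\subset\Delta$, the ideal $\fkm_{\Delta\setminus S}$ is spanned by the basis vectors $g\sigma_w\ne1$ with support in $S$.

Likewise, we give $v_\alpha\in\fka^*$ the support $\{\alpha\}$, and the members of a basis of $\fka_\Delta^*$ the empty support (cf. (\ref{aI})). Exterior and tensor products of these vectors form a basis of $\CB_\emptyset$. We define the support of such a product as the union of the supports of its factors. Then $\CB_{\Delta\setminus S}$ is spanned by the basis vectors with support in $S$.

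For the differential $\sum_{\alpha\in\Sigma}\varepsilon_\alpha$, a basis vector with support $S_0\subset\Sigma$ contributes a constant cube over $S_0\subset S\subset\Sigma$. This is acyclic unless $S_0=\Sigma$. Consequently,
\begin{equation}\label{Bbar}
H^{n+|\Sigma|}(\CK_\Sigma)\cong H^n(\overline\CB_\Sigma),\qquad\text{where }\ \overline\CB_\Sigma:=\CB_{\Delta\setminus\Sigma}\Big/\sum_{S\subsetneq\Sigma}\CB_{\Delta\setminus S},
\end{equation}
compatibly with products up to sign. The basis vectors with support $\Sigma$ form a basis of $\overline\CB_\Sigma$.

\textit{Step 3.} A factor $g\sigma_w$ of polynomial degree $m\ge1$ has degree $2m-1$ in $\CB_\emptyset$, and its support has at most $m$ elements. So the degree of any factor is at least the size of its support. Equality holds only for the $v_\alpha$ and the $\sigma_a:=\sigma_{s_a}$. It follows that $\overline\CB_\Sigma$ vanishes in degrees less than $|\Sigma|$, which gives the first assertion. In degree $|\Sigma|$, it has the basis
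$$b(S,a_1\ldots a_s):=\pm\, v_S\otimes[\sigma_{a_1}|\ldots|\sigma_{a_s}].$$
Here $S\subset\Sigma$, the vector $v_S$ is the ordered exterior product of the $v_\alpha$, $\alpha\in S$, and $a_1\ldots a_s$ is a word in $\tilde\Delta$ such that $r(a_1),\ldots,r(a_s)$ is an enumeration of $\Sigma\setminus S$. The sign is that of the permutation which sorts $(S,r(a_1),\ldots,r(a_s))$. With this normalization, the product of $b(S,\mathbf a)$ and $b(S',\mathbf a')$ is the sum of the $b(S\sqcup S',\mathbf a'')$ over all shuffles $\mathbf a''$ of $\mathbf a$ and $\mathbf a'$, up to a sign depending only on $\Sigma$ and $\Sigma'$.

We compute the differential. For $a\ne a'$, we have $\partial_a(\sigma_a\sigma_{a'})=\sigma_{a'}$ and $\partial_{a'}(\sigma_a\sigma_{a'})=\sigma_a$, and the other operators kill $\sigma_a\sigma_{a'}$. Hence, modulo $R^{\tilde W}$,
$$\sigma_a\sigma_{a'}\equiv\begin{cases}\sigma_{s_as_{a'}}+\sigma_{s_{a'}s_a}&\text{if $a,a'$ are adjacent in $\tilde\Delta$,}\\ \sigma_{s_as_{a'}}&\text{else.}\end{cases}$$
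In the first case, each term has a support with at most one element. The corresponding summand of the differential then vanishes in $\overline\CB_\Sigma$. In the second case, $\sigma_{s_as_{a'}}=\sigma_{s_{a'}s_a}$ has support $\{r(a),r(a')\}$, and the summand is a basis vector up to sign. It arises from exactly two words, with opposite signs. Therefore $\sum\gamma(S,\mathbf a)\,b(S,\mathbf a)$ is a cocycle if and only if $\gamma(S,\mathbf a)$ is unchanged when one swaps two consecutive letters of $\mathbf a$ which are not adjacent in $\tilde\Delta$.

\textit{Step 4.} Let $\fkn$ be the product of the subalgebra of $\fkg$ generated by root vectors $e_a$, $a\in r^{-1}(\Delta)$, and of an abelian Lie algebra with basis $(y_\alpha)_{\alpha\in\Delta}$. We grade it by $\deg e_a=r(a)$ and $\deg y_\alpha=\alpha$. By Serre's theorem, the first factor is defined by the relations $[e_a,e_{a'}]=0$ for non-adjacent $a,a'$, and by relations in which some generator occurs at least twice. The latter play no role in degree $\sum_{\alpha\in\Sigma}\alpha$. So the cocycles of Step 3 are exactly the linear forms
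$$\Big(\prod_{\alpha\in S}y_\alpha\Big)e_{a_1}\cdots e_{a_s}\longmapsto\gamma(S,a_1\ldots a_s)$$
on the component of $U(\fkn)$ of this degree. The shuffle product is dual to the coproduct of $U(\fkn)$.

By the Poincar\'e--Birkhoff--Witt theorem, the graded dual of $U(\fkn)$ is the polynomial ring on a homogeneous basis of $\fkn^*$. Only those variables matter whose degree is a sum of distinct elements of $\Delta$. A sum of distinct simple roots is a root if and only if they form a non-empty connected subdiagram. So these variables are indexed by $\Delta$ and by the thin subsets of $\tilde\Delta$. Together with (\ref{Bbar}), this gives $H^{2|\Sigma|}(\CK_\Sigma)\cong\CR_\Sigma$, compatibly with products.
\end{proof}

Gehrmann \cite{Ge} and Qian \cite{Q} encode $\CL$-invariants as hyperplanes in the first non-vanishing Ext-groups. Following \cite[Section 1.2]{Q}, we call a family of hyperplanes $\CL_\Sigma\subset\CR_\Sigma$, $\Sigma\subset\Delta$, a \textit{system of Breuil--Schraen $\CL$-invariants} if
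$$\prod_{\alpha\in\Sigma}v_\alpha\notin\CL_\Sigma\quad\text{and}\quad\CL_\Sigma\cdot\CR_{\Sigma'}\subset\CL_{\Sigma\sqcup\Sigma'}$$
for all disjoint $\Sigma,\Sigma'$.

\begin{corollary}\label{Linv}
The systems of Breuil--Schraen $\CL$-invariants are the $E$-points of an affine space with one coordinate for each thin subset of $\tilde\Delta$. If $\bG$ is split, its dimension equals the number of positive roots if and only if every component of the root system has type $A$.
\end{corollary}
\begin{proof}
Let $\phi_\Sigma$ be the linear form with kernel $\CL_\Sigma$ and value $1$ on $\prod_{\alpha\in\Sigma}v_\alpha$. The second condition says that $\phi_{\Sigma\sqcup\Sigma'}(xx')=\phi_\Sigma(x)\phi_{\Sigma'}(x')$. So the systems correspond to the algebra homomorphisms $\CR\to E$ sending every $v_\alpha$ to $1$. For split $\bG$, the thin subsets correspond to the positive roots all of whose coefficients are at most one. The highest root of an irreducible root system has this property only in type $A$.
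\end{proof}

\begin{remark}\label{count}
For split $\bG$, the non-critical Hodge filtrations on a Steinberg parameter form the big cell in the flag variety of the dual group. Its dimension is the number of positive roots. Corollary \ref{Linv} gives $3$ parameters instead of $4$ for $\Sp_4$, and $44$ instead of $120$ for $E_8$. So the matching of the two parameter spaces, which is proposed for $\GL_n$ in \cite{Q}, has no direct analogue in the other types.
\end{remark}

\begin{theorem}\label{series}
For split semisimple groups, we have $h_{B_d}=h_{C_d}$, and the formulas (\ref{typeA}) and (\ref{typeC}) hold.
\end{theorem}
\begin{proof}
By (\ref{Hexplicit}), the complex $\CK_\Delta$ of a split group depends only on the action of the Weyl group on $\fkt$. This gives $h_{B_d}=h_{C_d}$ and $h_{\GL_{d+1}}=(1+t)^2h_{A_d}$.

For $\GL_m$, the ring $\CH_\Delta$ is the exterior algebra on $\det\in\fka^*$ and on the power sums $p_1,\ldots,p_m$. The power sums $p_i$ with $i>m$ lie in $\fkm_\Delta^2$. Under restriction to $\GL_a\times\GL_{m-a}$, each generator goes to the sum of the corresponding classes of the two factors. Thus the dual of $\CH_\Delta$ is
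$$\Lambda_m:=\Wedge(x_0,x_1,\ldots,x_m),\qquad\deg x_0=1,\quad\deg x_i=2i-1\ \ (i\ge1),$$
and restriction is dual to the multiplication $\Lambda_a\otimes\Lambda_{m-a}\to\Lambda_m$. Put $\Lambda_0:=E$, let $\xi$ be a central variable, and consider the algebra $\Lambda:=\bigoplus_{m\ge0}\Lambda_m\xi^m$ with augmentation ideal $\Lambda_+$. We define a $\Lambda$-module by
$$M:=\Lambda_+\quad\text{in type }A,\qquad M:=\bigoplus_{m\ge0}\Wedge(x_2,x_4,\ldots,x_{2m})\,\xi^m\quad\text{in type }C.$$
In the second case, $x_0$ and the $x_i$ with odd $i$ act by zero. The basic invariants of $\Sp_{2m}$ are $p_2,p_4,\ldots,p_{2m}$, so this action is dual to the restriction from $\Sp_{2(a+m)}$ to $\GL_a\times\Sp_{2m}$.

For $|S|=s$, the group $\bL_{\Delta\setminus S}$ is a product $\GL_{a_1}\times\ldots\times\GL_{a_s}\times\bG'$. Here $\bG'=\GL_m$ with $m\ge1$ if $\bG=\GL_{d+1}$, and $\bG'=\Sp_{2m}$ with $m\ge0$ if $\bG=\Sp_{2d}$. Hence the dual of $\CK_\Delta$ is the part of $\xi$-degree $d+1$, respectively $d$, of the bar complex $\bigoplus_s\Lambda_+^{\otimes s}\otimes M$. This complex computes $\Tor^\Lambda_*(E,M)$.

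The element $\xi$ is a non-zero-divisor on $\Lambda$ and on $M$. So these Tor-groups are those of $M/\xi M$ over $\Lambda/\xi\Lambda=E\oplus N$, where $N=\bigoplus_{m\ge1}(\Lambda_m/\Lambda_{m-1})\xi^m$. For $a,m\ge1$, we have $\Lambda_a\Lambda_m=\Lambda_{\max(a,m)}\subset\Lambda_{a+m-1}$. Thus $N^2=0$, and $\Lambda_+M=\xi M$ in type $A$. The last equality also holds in type $C$, because $2\le2i\le a$ implies $i\le a-1$. So the bar complex of $M/\xi M$ over $E\oplus N$ has zero differential, and
\begin{equation}\label{tor}
\Tor_s^\Lambda(E,M)\cong N^{\otimes s}\otimes M/\xi M.
\end{equation}

By Theorem \ref{main}, a class in (\ref{tor}) of degree $k$ in the $x_i$ contributes $t^{k+s-d}$ to $h_\bG(t)$. The Poincar\'e polynomial of $\Lambda_m/\Lambda_{m-1}$ is
$$n_1=2t+t^2,\qquad n_m=t^{2m-1}(1+t)^2\prod_{i=2}^{m-1}(1+t^{2i-1})\quad(m\ge2).$$
So each factor $N$ contributes $\sum_{m\ge1}t^{1-m}n_mu^m=c(t,u)$ to the generating series. The factor $M/\xi M$ contributes
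$$(1+t)^2+\sum_{d\ge1}t^{-d}n_{d+1}u^d,\qquad\text{respectively}\qquad1+\sum_{d\ge1}t^{-d}\,t^{4d-1}u^d\prod_{i=1}^{d-1}(1+t^{4i-1}).$$
Summing over $s$, and dividing by $(1+t)^2$ in type $A$, we obtain the two formulas.
\end{proof}

\begin{example}\label{examples}
\begin{enumerate}
\item[a)] Formula (\ref{typeA}) gives
\begin{align*}
h_{\PGL_2}&=2t+2t^2,\\
h_{\PGL_3}&=5t^2+9t^3+3t^4+t^6,\\
h_{\PGL_4}&=13t^3+32t^4+22t^5+6t^6+5t^7+2t^8+t^9+t^{12}.
\end{align*}
The lowest coefficients $2$ and $5$ are those of \cite{Br} and \cite{Sr}. For $\PGL_3$, the space $\CR_\Delta$ has the basis $v_1v_2$, $v_1\ell_2$, $\ell_1v_2$, $\ell_1\ell_2$, $\ell_{\{1,2\}}$.

\item[b)] Let $\bG$ be split and simple of rank two, with Coxeter number $\eta\in\{3,4,6\}$. Then $\CH_\Delta$ has generators in degrees $3$ and $2\eta-1$. The first restricts non-trivially to both maximal Levi subgroups, and the second restricts to zero. A direct inspection of (\ref{Kintro}) gives
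$$h_\bG=5t^2+8t^3+3t^4+t^{2\eta-3}+t^{2\eta}.$$
For $\eta=3$ and $\eta=4$, this agrees with Theorem \ref{series}. The case $\eta=6$ is $G_2$.

\item[c)] Let $K'/\BQ_p$ have degree $f$, and regard $\PGL_3(K')$ as a locally $\BQ_p$-analytic group. Then $\tilde\Delta$ consists of $f$ copies of $A_2$, and $\dim\Ext^2_G(V_\Delta,V_\emptyset)=(f+1)^2+f$.

\item[d)] Let $G$ be the general linear group of a non-commutative central division algebra over $K$. Then $r^{-1}(\Delta)$ maps bijectively onto $\Delta$ and contains no adjacent vertices. So the thin sets are singletons, and $\dim\Ext_G^{\delta(I,J)}(V_I,V_J)=2^{|I\setminus J|}$. For $J\subset I$, this space is spanned by Yoneda products of classes of degree one.
\end{enumerate}
\end{example}

\end{document}
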